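# On the isomorphism problem for special flows over irrational rotations

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is shown that von Neumann flows, that is, special flows over irrational rotations under piecewise $C^1$ functions whose jumps have non-zero sum, satisfy the analogue of Ratner's joining theorem. If one of the two rotation numbers satisfies $\inf_q q^2\|q\alpha\|>0$, then every ergodic joining other than the product comes from an affine map between the bases and a cohomology between the roofs. This arithmetic condition is optimal. For piecewise $C^2$ roofs with one jump and almost every $\alpha$, the spectrum determines the flow up to isomorphism and reversal of time. Isomorphisms between Arnold flows over rotations of Roth type are also shown to be of affine origin.

## 1. Introduction

The isomorphism problem of ergodic theory goes back to von Neumann [13], who solved it for ergodic flows with discrete spectrum: there the spectrum is a complete invariant. In the same article he gave examples with continuous spectrum. These are the special flows over an irrational rotation by $\alpha$ under a piecewise $C^1$ function $f$ with $S_f=\int f'\neq0$, now called *von Neumann flows*.

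For $\alpha$ with bounded partial quotients, Frączek and Lemańczyk [6] found in these flows the controlled divergence of orbits which Ratner had discovered in horocycle flows. They deduced mild mixing and the finiteness of fibres of joinings. In [7] they obtained examples with minimal self-joinings. Ratner's theory [15, 16] goes further: it compares *different* flows and shows that their isomorphisms and joinings are algebraic.

For von Neumann flows only parts of such a comparison have been available. For roofs with one jump, $|S_f|$ is an isomorphism invariant (Kanigowski and Solomko [11]), and different values of $|S_f|$ give disjoint flows (Dong and Kanigowski [3]). Sheng [17] obtained spectral disjointness for almost every choice of the rotations. For almost every $\alpha$ the flow is not isomorphic to its inverse [4]. To our knowledge it was not known whether the flow determines its rotation number, up to the natural action of $GL_2(\mathbb Z)$.

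Our main result (Theorem 8) is that, if $\inf q^2\|q\alpha\|>0$, then **every non-product ergodic joining of a von Neumann flow over $\alpha$ with any other von Neumann flow is algebraic**. This means that it is induced by a map
$$(x,s)\mapsto(\kappa x+z,\ s+u(x)).$$
The number, positions and sizes of the jumps are arbitrary. For every other irrational $\alpha$, and every roof, the conclusion fails (Theorem 10).

For roofs with one jump we prove a **spectral** classification, parallel to von Neumann's theorem on discrete spectrum (Theorem 13 and Corollary 14). Let $\inf q^{4/3}\|q\alpha\|>0$, which holds for almost all and for all algebraic irrationals. Let $f,g$ be piecewise $C^2$, and let $\beta$ be any irrational. Then the flows $(\alpha,f)$ and $(\beta,g)$ are isomorphic if and only if
$$\frac{(1,\alpha)}{\int f}=A\,\frac{(1,\beta)}{\int g}\quad\text{and}\quad S_g=\det A\cdot S_f\qquad\text{for some }A\in GL_2(\mathbb Z).$$
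Unless one flow is isomorphic to the other or to its inverse, they are spectrally disjoint. This classifies, in particular, the mildly mixing components of the singular flows on the torus constructed in [6].

The method also applies to Arnold flows, the ergodic components of typical smooth area-preserving flows on the torus with saddle loops. For typical Arnold flows, disjointness of rescalings [10] and minimal self-joinings [19] are known. We show that over rotations of Roth type all factor maps between Arnold flows are algebraic (Theorem 16).

Several ingredients are borrowed. Lemma 2 is a form of Ratner's argument [16], and the avoidance of a finite set of sums of jumps in Proposition 3 comes from [6]. Section 6 uses the scheme of [1]. Weak limits which are averages of the flow were used for spectral questions in [5] and [2]. The expansion in Lemma 11 is in the spirit of Veech [18].

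## 2. Basic definitions and notation

We identify $\mathbb T=\mathbb R/\mathbb Z$ with $[0,1)$. We write $|A|$ for Lebesgue measure and $\|x\|$ for the distance from $x$ to $\mathbb Z$.

For irrational $\alpha$ let $\Gamma_\alpha=\mathbb Z+\mathbb Z\alpha$, and let $n(\gamma)$ be the coefficient of $\alpha$ in $\gamma\in\Gamma_\alpha$. The number $v\wedge w=v\,n(w)-w\,n(v)$ is an integer, which vanishes exactly when $v,w$ are rationally dependent. An element is *primitive* if it is not a proper multiple of another one.

Let $p_N/q_N$ be the convergents of $\alpha$ and $\xi_N=q_N\alpha-p_N$. Then $1/(2q_{N+1})<|\xi_N|<1/q_{N+1}$, and both $(q_N)$ and $(\xi_N)$ satisfy $x_{N+1}=a_{N+1}x_N+x_{N-1}$. We say that $\alpha$ is of *type $\tau$* if $\inf q^\tau\|q\alpha\|>0$, or equivalently $q_{N+1}=O(q_N^\tau)$. The type is preserved by rational Möbius maps.

For $f:\mathbb T\to\mathbb R$ let $f^{(n)}$, $n\in\mathbb Z$, be its cocycle of Birkhoff sums. Put
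$$f_\gamma=f^{(n(\gamma))},\qquad m_f=\int f,\qquad \omega_f=(1,\alpha)/m_f .$$
The group $\Gamma_\alpha$ acts on $\mathbb R^2$ by $(x,s)\mapsto(x+\gamma,s-f_\gamma(x))$. If $\inf f>0$, then $X=\{(x,s):0\le x<1,\ 0\le s<f(x)\}$ is a fundamental domain. Let $\pi_f:\mathbb R^2\to X$ be the projection. The special flow $T=(\alpha,f)$ is given by $T_t\pi_f(x,s)=\pi_f(x,s+t)$, and it preserves normalized area $\mu$. We call $x$ the *base* of $(x,s)\in X$. For $v,w\in\Gamma_\alpha$,
$$\pi_f(x,s+f_v(x))=\pi_f(x+v,s),\tag{1}$$
$$f_v(x+w)-f_v(x)=f_w(x+v)-f_w(x).\tag{2}$$
A second flow will always be $V=(\beta,g)$, acting on $(Y,\nu)$.

Except in Section 8, roofs are positive and $C^1$ on the closure of each of finitely many arcs, and $S_f=\int f'\neq0$. Such flows are weakly mixing [13, 9], so every $T_t$ with $t\ne0$ is ergodic.

Let $k$ be the number of discontinuities. A *crossing* in $f^{(n)}(x+\delta)-f^{(n)}(x)$ is an index $l$ of the sum together with a discontinuity lying between $x+l\alpha$ and $x+\delta+l\alpha$. We use five elementary facts.

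**(F1)** The difference $f^{(n)}(x+\delta)-f^{(n)}(x)$ equals $(S_f+o(1))n\delta$ plus one signed jump for each crossing. The term $o(1)$ is bounded, and tends to $0$ uniformly as $|n|\to\infty$, by unique ergodicity. The $L^1$ norm of the difference is at most $|n\delta|\operatorname{Var}f$.

**(F2)** Any $q_{N+1}$ consecutive indices give at most $k(2q_{N+1}|\delta|+1)$ crossings, because the corresponding points are $1/(2q_{N+1})$-separated.

**(F3)** For $x$ outside a set of measure $4kc$, no point $x+l\alpha$ with $0\le l\le cq_{N+1}$ lies within $c/q_N$ of a discontinuity. Indeed, reducing $l$ modulo $q_N$ moves the point by at most $c/q_N$.

**(F4)** We have $f^{(n)}=nm_f+o(n)$ uniformly. For primitive $\gamma$, Koksma's inequality [12] gives $|f_\gamma-m_fn(\gamma)|\le(1+2|\gamma\,n(\gamma)|)\operatorname{Var}f$.

**(F5)** Suppose that $F_i:\mathbb T\to\mathbb R^d$ converge in law to $P$, and $F_i(\cdot+\alpha)-F_i\to0$ in measure. Then $((x,s),F_i(x))$ converges in law to $\mu\otimes P$. Indeed, for $\psi\in C_c(\mathbb R^d)$ the weak limits of $\psi(F_i)$ are invariant, hence constant (cf. [4]).

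We give $X$ the topology of the torus, identifying it with the suspension of the rotation by $(x,s)\mapsto(x,s/f(x))$. Call $x$ *regular* if its orbit contains no discontinuity. For regular $x$, the map $\pi_f$ is continuous at every point $(x,s)$.

## 3. Construction of algebraic joinings

**Definition 1.** Let $\Gamma\subset\Gamma_\alpha$ have finite index, let $\kappa\ne0$ satisfy $\kappa\Gamma\subset\Gamma_\beta$, and let $z\in\mathbb R$. Suppose that a measurable $u:\mathbb R\to\mathbb R$ satisfies
$$f_\gamma(x)-g_{\kappa\gamma}(\kappa x+z)=u(x+\gamma)-u(x)\quad\text{a.e., for all }\gamma\in\Gamma.\tag{3}$$
Then the map $(x,s)\mapsto(\pi_f(x,s),\pi_g(\kappa x+z,s+u(x)))$ is $\Gamma$-invariant. It sends the normalized area of $\mathbb R^2/\Gamma$ to an ergodic joining of $T$ and $V$. Such joinings are called *algebraic*. A factor map is algebraic if its graph joining is.

If this joining is the graph of an isomorphism, comparison of first coordinates shows that $\kappa\Gamma_\alpha=\Gamma_\beta$ and that (3) holds on all of $\Gamma_\alpha$.

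*Remark 1.* The group $\Gamma$ has a basis $a,\ b\alpha+c$ with integers $a,b>0$ and $c$. So the finite cover $\mathbb R^2/\Gamma$ of $T$ is again a von Neumann flow, with rotation $(b\alpha+c)/a$ and roof $x\mapsto f^{(b)}(ax)$.

*Remark 2.* Let $d\in\mathbb N$. Suppose that $w_N\in\Gamma_\beta$ satisfy $w_N\to0$ and $m_gn(w_N)\sim d\,m_fq_N$, and that
$$\Delta_N:=w_{N+1}-a_{N+1}w_N-w_{N-1}$$
vanishes for large $N$. Every solution of this recurrence is a linear combination of $\xi_N$ and $q_N$. Hence $w_N=\kappa d\xi_N$ with $\kappa\neq0$, and for $\Gamma=d\Gamma_\alpha$ and some real $c$,
$$\kappa\Gamma\subset\Gamma_\beta,\qquad m_gn(\kappa\gamma)=m_fn(\gamma)+c\gamma\quad(\gamma\in\Gamma).\tag{4}$$
Write $\kappa(1,\alpha)=B(1,\beta)$ with $B$ a rational matrix. By (4), $\kappa v\wedge\kappa w=\kappa(m_f/m_g)\,v\wedge w$, so $\det B=\kappa m_f/m_g$. Thus $A=B/\det B$ satisfies
$$\omega_f=A\omega_g,\qquad \det A=m_g/(\kappa m_f).\tag{5}$$
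If $\kappa\Gamma_\alpha=\Gamma_\beta$, then $A\in GL_2(\mathbb Z)$.

Denote by $[\alpha,m,S]$ the flow with the linear roof $m+S(\{x\}-\frac12)$.

**Proposition 1.** *If $(1,\alpha)/m=A(1,\beta)/m'$ and $S'=\det A\cdot S$ with $A\in GL_2(\mathbb Z)$, then $[\alpha,m,S]\cong[\beta,m',S']$. The inverse of $[\alpha,m,S]$ is isomorphic to $[\alpha,m,-S]$.*

*Proof.* The quotient $\mathbb R^2/\Gamma_\alpha$ makes sense whenever $m>0$, so the intermediate roofs below need not be positive. Replacing $\alpha$ by $\alpha+1$ changes nothing. The reflection $x\mapsto-x$ gives $[\alpha,m,S]\cong[-\alpha,m,-S]$. The inverse flow is $[-\alpha,m,S]$, which proves the last claim.

Let $0<\alpha<1$ and $Q(x)=\frac S{2\alpha}x(x-\alpha)+(m-\frac S2)\frac x\alpha$, so that $Q(x+\alpha)-Q(x)=m+S(x-\frac12)$. The first return to $[0,\alpha)$ is $x'=x-1\bmod\alpha$, and the return time is $Q(x'+1)-Q(x)$. This is cohomologous to
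$$Q(x+1)-Q(x)=\frac m\alpha+S\Big(\frac x\alpha-\frac12\Big).$$
Hence $[\alpha,m,S]\cong[-1/\alpha,m/|\alpha|,S]$. By reflection this holds for $|\alpha|<1$, and then for all $\alpha$, since the operation is an involution. The three operations act on $\pm\omega$ by generators of $GL_2(\mathbb Z)$ and multiply $S$ by the determinant. ∎

## 4. Joinings

In this section $q_N$ and $\xi_N$ refer to $\beta$. Let $\lambda$ be a joining of $T$ and $V$ with finitely many ergodic components, none of which is the product. We call a point *generic* if both its bases are regular and it is generic for one of the components.

A joining invariant under $\mathrm{id}\times V_e$ with $e\neq0$ is the product, since $V_e$ is ergodic. Therefore the set
$$F=\{e:\ \mathrm{id}\times V_e\text{ sends some component of }\lambda\text{ to a component of }\lambda\}$$
is finite, and $F=\{0\}$ if $\lambda$ is ergodic. The map $\mathrm{id}\times V_e$ commutes with the flow and is continuous almost everywhere. So *if $p$ and $(\mathrm{id}\times V_e)p$ are both generic, then $e\in F$.* We write $K^\eta$ for the $\eta$-neighbourhood of $K$.

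**Lemma 2.** *Let $K$ be a compact set of generic points and let $I\subset\mathbb R\setminus F$ be compact. There is $\eta>0$ such that, whenever $|\delta|,|\delta'|\le\eta$ and $e\in I$, the points*
$$((x,s),(y,s'))\in X\times Y\quad\text{and}\quad(\pi_f(x+\delta,s),\pi_g(y+\delta',s'+e))$$
*are not both in $K^\eta$.*

*Proof.* Otherwise let $\eta\to0$ and pass to a limit. The limits of $x$ and $y$ are regular, so $\pi_f$ and $\pi_g$ are continuous there. We obtain $p\in K$ and $e\in I$ with $(\mathrm{id}\times V_e)p\in K$, which is impossible. ∎

*Remark 3.* For $v\in\Gamma_\alpha$, $w\in\Gamma_\beta$ and $p=((x,s),(y,s'))$, put
$$E(p)=f_v(x)-g_w(y),\qquad p^+=(T\times V)_{f_v(x)}p.$$
By (1), $p^+=(\pi_f(x+v,s),\pi_g(y+w,s'+E(p)))$. Thus, if $|v|,|w|\le\eta$ and $E(p)\in I$, then $p$ and $p^+$ are not both in $K^\eta$. On each orbit, $p\mapsto p^+$ is a piecewise translation whose multiplicity is bounded in terms of $\sup f/\inf f$.

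Define
$$\mathcal N_N(c_0,c_1,c_2)=\{\delta+i\beta\in\mathbb T:\ |i|\le c_2q_N,\ \ c_1/q_{N+1}\le|\delta|\le c_0/q_N\}.$$

**Proposition 3.** *Let $\lambda$ be a self-joining of $V$ as above. There are $\zeta=\zeta(g)\in(0,\frac1{10})$ and $c_0=c_0(g,F)>0$, and for each $c_1\in(0,c_0)$ there is $c_2=c_2(g,c_1)>0$, with the following property. For every compact set $K$ of generic points there are $\eta>0$ and $N_0$ such that, if $N\ge N_0$ and the orbit of $(P,P')\in Y\times Y$ spends at most a fraction $\zeta$ of the time interval $[0,2q_{N+1}\sup g]$ outside $K^\eta$, then the bases $y,y'$ of $P,P'$ satisfy $y'-y\notin\mathcal N_N(c_0,c_1,c_2)$.*

*Proof.* Let $\Sigma$ be the finite set of sums of at most $12k$ signed jumps of $g$. Choose $c_0<1$ so that distinct points of $\Sigma\cup F$ are more than $4|S_g|c_0$ apart.

Suppose that $y'-y=\delta+i\beta\in\mathcal N_N$. Put $q=q_N$, $Q=q_{N+1}$ and
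$$b=\max\big(1,\lfloor c_1/(q|\delta|)\rfloor\big),\qquad w=b\xi_N,\qquad n=bq.$$
Then $n\le Q$, $|w|\le b/Q$ and $c_1/2\le n|\delta|\le c_0$.

Let $0\le l<Q$, and consider a time $t$ at which $V_tP$ has base $y_l=y+l\beta$. By (F1) and (F2), the base of $V_tP'$ is $y_l+\delta+j\beta$ with $|j|\le J=C(c_2q+Q|\delta|+1)$, where $C=C(g)$. Note that $Jb/Q\le C(c_2+2/q)$. By (2), the quantity $E$ of Remark 3, with $v=w$, satisfies
$$-E=\big[g^{(n)}(y_l+\delta)-g^{(n)}(y_l)\big]+\big[g^{(j)}(y_l+\delta+w)-g^{(j)}(y_l+\delta)\big].$$

We average over $l$, using (F2). The mean number of crossings in the first bracket is at most $nk(2Q|\delta|+1)/Q\le3k$. In the second bracket, with all indices in $[-J,J]$ counted, it is at most $3kb(2J+1)/Q$. This is below $1/4$ if $c_2$ is small and $N$ is large.

Hence, for at least half of the indices $l$, the first bracket has at most $12k$ crossings and the second has none. For these $l$, (F1) gives
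$$E\in\Sigma-(S_g+o(1))n\delta+O(c_2+1/q).$$
If $c_2$ is small compared with $c_1$, then $E$ lies at distance between $|S_g|c_1/4$ and $2|S_g|c_0$ from a point of $\Sigma$. So $E$ belongs to a fixed compact set disjoint from $F$.

By Remark 3, for each such time $t$ the orbit is outside $K^\eta$ at time $t$ or at time $t+g_w(y_l)$. Such times fill a fraction of $[0,2Q\sup g]$ which is bounded below in terms of $g$ alone. Take $\zeta$ smaller than this bound. ∎

**Lemma 4.** *Given $c_0>c_1>0$ and $c_2>0$, there is $M$ with the following property. If $z_1,\dots,z_M\in\mathbb T$ and, for all large $N$, no difference $z_a-z_b$ lies in $\mathcal N_N(c_0,c_1,c_2)$, then $z_a-z_b\in\mathbb Z\beta$ for some $a\neq b$.*

*Proof.* Take $N$ large and write $z_a=\delta_a+i_a\beta$ with $0\le i_a<q_N$ and $|\delta_a|\le2/q_N$. If $M$ is large, some pair has $|i_a-i_b|\le c_2q_N$ and $|\delta_a-\delta_b|\le c_0/q_N$. If $\delta_a\ne\delta_b$, then $z_a-z_b\in\mathcal N_{N'}$ for the largest $N'\ge N$ with $|\delta_a-\delta_b|\le c_0/q_{N'}$. Hence $\delta_a=\delta_b$. ∎

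For bounded partial quotients the next statement is in [6].

**Proposition 5.** *An ergodic joining $\rho\ne\mu\otimes\nu$ of two von Neumann flows is a finite extension of each of them.*

*Proof.* By symmetry and ergodicity, it suffices to exclude that the conditional measures of $\rho$ over $X$ are non-atomic. Suppose they are. Draw $P_1,P_2,\ldots\in Y$ conditionally independently over $p\in X$, and pass to a typical ergodic component of the law of $(p,P_1,P_2,\dots)$. In this component each $(p,P_a)$ has law $\rho$, and the points $P_a$ are distinct.

Choose $G\in L^2_0(\nu)$ whose conditional expectation $H$ on $X$ is non-zero. Then $\langle G(P_a),H(p)\rangle=\|H\|^2$ for all $a$. By Bessel's inequality, no infinite family of the $P_a$ is pairwise independent. By Ramsey's theorem, there is an infinite family in which the law of every pair is a non-product ergodic self-joining.

For all these pairs $F=\{0\}$, so the constants $c_0$, $c_1=c_0/2$ and $c_2$ are the same. The ergodic theorem, Proposition 3 and Lemma 4 show that, almost surely, $P_b=V_eP_a$ for some $a\ne b$ and some $e$. Both $(p,P_a)$ and $(p,P_b)$ are generic for $\rho$. Hence $e=0$, a contradiction. ∎

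## 5. Rigidity for the von Neumann class of functions

Fix an ergodic joining $\rho\ne\mu\otimes\nu$ and put
$$\kappa=\frac{S_f/m_f}{S_g/m_g}.$$
In this section $q_N,\xi_N$ refer to $\alpha$, and $q'_N$ refers to $\beta$.

By Proposition 5, the conditional measure of $\rho$ over $(x,s)$ is uniform on $V_s\mathcal Y(x)$, where
$$\mathcal Y(x)=\{P_1(x),\dots,P_r(x)\},\qquad \mathcal Y(x+\gamma)=V_{f_\gamma(x)}\mathcal Y(x)\quad(\gamma\in\Gamma_\alpha).$$
Write $P_a(x)=(\varphi_a(x),u_a(x))\in Y$. Since $\rho$ projects to $\nu$, the law of each $\varphi_a$ has bounded density. Applying $\mathrm{id}\times V_e$ to $\rho$ does not affect algebraicity, so we may assume that $u_a>0$ almost everywhere.

Let $\lambda$ be the self-joining of $V$ obtained by drawing two points independently from the same fibre. It has at most $r^2$ ergodic components. None of them is the product, because $\rho$ is also finite over $Y$.

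We discard an invariant null set of $x$, so that the above relations hold everywhere and all points $((x,0),P_a(x))$ and $(P_a(x),P_b(x))$ are generic. A *Lusin set* is a compact set $L_0\subset(0,1)$ of the remaining points on which all $\varphi_a,u_a$ are continuous. It gives compact sets of generic points
$$K_\rho=\{(\pi_f(x,s),V_sP_a(x))\},\qquad K_\lambda=\{(V_sP_a(x),V_sP_b(x))\},$$
where $x\in L_0$, $0\le s\le\sup f$ and $a,b\le r$.

Let $\zeta'=\zeta\inf f/(10\sup f)$. Let $L_0^*$ consist of those $x\in L_0$ for which, for every $n\ge1$, at most $\zeta'n$ of the points $x_l=x+l\alpha$, $0\le l<n$, lie outside $L_0$. By the maximal ergodic theorem, $|L_0^*|\to1$ as $|L_0|\to1$.

**Lemma 6.** *For every $\varepsilon>0$ there are a set $L=L_0^*$ with $|L|>1-\varepsilon$ and, for all small $h>0$, sets $L_h\subset L$ with $|L_h|>1-2\varepsilon$, such that*
$$\|\varphi_a(x+\delta)-\varphi_a(x)-\kappa\delta\|\le\varepsilon h$$
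*whenever $x\in L_h$, $x+\delta\in L$, $|\delta|\le h$ and $a\le r$.*

*Proof.* Fix $L_0$, and then a small $c_1$. Take $\eta$ and $N_0$ from Proposition 3 for $K_\lambda$. Next fix a small $\theta>0$. Put $W=\theta/h$ and define $M$ by $q'_M\le W<q'_{M+1}$. With $C$ large in terms of $f$ and $g$, let $L_h$ consist of those $x\in L$ such that:

- no $x_l$ with $0\le l\le CW$ is within $h$ of a discontinuity of $f$;
- no $\varphi_a(x)+l\beta$ with $0\le l\le c_1W$ is within $c_1/q'_M$ of a discontinuity of $g$.

By (F3), $|L\setminus L_h|=O(\theta+c_1)<\varepsilon$.

Let $x'=x+\delta$, and let $\delta'$ be the smallest representative of $\varphi_a(x')-\varphi_a(x)$. Then $\delta'\to0$ uniformly as $h\to0$. Put $\sigma_l=f^{(l)}(x')-f^{(l)}(x)$, which is $O(\theta)$ for $l\le CW$.

Call a time $t$ *good* if $T_t(x,0)=(x_l,s)$ with $x_l,x'_l\in L_0$. Good times fill all but a fraction $\zeta$ of every interval $[0,t_0]$ with $t_0\ge\sup f$. At a good time $t\le2W\sup g$ we have, for some $b,b'$,
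$$(V_tP_a(x),V_tP_a(x'))=(V_sP_b(x_l),V_{s-\sigma_l}P_{b'}(x'_l))\in K_\lambda^\eta,$$
provided $\theta$ and $h$ are small. Proposition 3 with $i=0$ now shows that, for $N_0\le N<M$, the inequality $|\delta'|\le c_0/q'_N$ implies $|\delta'|<c_1/q'_{N+1}$. By induction, $|\delta'|<c_1/q'_M$.

Consequently neither pair of orbits meets a crossing before some time $t_1$ of order $c_1W$. Let $t\le t_1$ be good, and write $T_t(x,0)=(x_l,s)$ and $V_tP_a(x)=(y,s')$. Then the $(T\times V)_{t+\sigma_l}$-image of $((x',0),P_a(x'))$ is
$$(\pi_f(x_l+\delta,s),\ \pi_g(y+\delta',s'+e)),$$
where, by (F1) and (F4), as $h\to0$ and $t\to\infty$,
$$e=(S_f/m_f+o(1))\,\delta t-(S_g/m_g+o(1))\,\delta't+o(1).$$
Both this point and $((x_l,s),(y,s'))$ lie in $K_\rho$.

Suppose that $|\delta'-\kappa\delta|>\varepsilon h$ along a sequence $h\to0$. Let $t_2=\min(t_1,|\delta'-\kappa\delta|^{-1})$, which tends to infinity, and take a good $t\in[t_2/2,t_2]$. Then $|e|$ stays bounded and bounded away from $0$. This contradicts Lemma 2 for $\rho$. ∎

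**Lemma 7.** *If $\alpha$ or $\beta$ is of type $2$, then both are, and (4) holds with $\Gamma=r!\,\Gamma_\alpha$.*

*Proof.* Apply Lemma 6 with $h=r|\xi_N|$ and with $\varepsilon=\varepsilon_N\to0$ slowly. Choose $x_0$ such that $x_0+b\xi_N\in L_h$ for $0\le b\le r$. The orbit of $P_1(x_0)$ passes through the fibres over these $r+1$ points, and two of the passages carry the same label. So there are $a$, $1\le b\le r$ and $x$, with $x,x+b\xi_N\in L_h$, such that
$$V_{f_{b\xi_N}(x)}P_a(x)=P_a(x+b\xi_N).$$
The smallest representative $w$ of $\varphi_a(x+b\xi_N)-\varphi_a(x)$ then lies in $\Gamma_\beta$, and
$$w\sim\kappa b\xi_N,\qquad g_w(\varphi_a(x))=f_{b\xi_N}(x)+O(1).\tag{6}$$

Put $d=r!$ and $w_N=(d/b)w$. Then $w_N\sim\kappa d\xi_N$ and $m_gn(w_N)\sim dm_fq_N$. It follows that $|w_N\wedge w_{N+1}|\to d^2|\kappa|m_f/m_g\ne0$. So $w_N$ is a bounded multiple of a primitive element, and $w_Nn(w_N)=O(1)$. By (F4) and (6), the functions
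$$E_N=f_{d\xi_N}(x)-g_{w_N}(y)$$
are uniformly bounded on $X\times Y$. By Remark 3, $E_N\to0$ in $\rho$-measure. Integrating and using (F5), we obtain
$$m_gn(w_N)-dm_fq_N\to0.\tag{7}$$

If $\beta$ is of type 2, then $|w_N|\ge c\,n(w_N)^{-2}$, and so $\alpha$ is of type 2. Thus $a_{N+1}=O(q_N)$ in either case. The defect $\Delta_N$ of Remark 2 satisfies $\Delta_N=o(1/q_N)$. By (7), it also satisfies $n(\Delta_N)=o(a_{N+1})=o(q_N)$.

Hence the integers $\Delta_N\wedge w_N$ and $\Delta_N\wedge w_{N-1}$ tend to zero. Since $w_N$ and $w_{N-1}$ are independent, $\Delta_N=0$ for large $N$. Remark 2 gives (4), and (4) implies that $\beta$ is of type 2. ∎

**Theorem 8.** *Let $T=(\alpha,f)$ and $V=(\beta,g)$ be von Neumann flows, and let $\alpha$ or $\beta$ be of type $2$. Then every ergodic joining of $T$ and $V$ is either the product joining or an algebraic joining with $\kappa=(S_f/m_f)/(S_g/m_g)$.*

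*Proof.* Let $\rho$ be non-product, and let $\Gamma$ be as in Lemma 7. Lift $\rho$ to an ergodic joining of the covers $\mathbb R^2/\Gamma$ and $\mathbb R^2/\kappa\Gamma$. If the lift is algebraic, so is $\rho$. By Remark 1 we may therefore assume that $\kappa\Gamma_\alpha=\Gamma_\beta$ and that (4) holds on $\Gamma_\alpha$.

For large $N$, the numbers $\kappa\xi_N,\kappa\xi_{N+1}$ form a basis of $\Gamma_\beta$ with opposite signs, decreasing absolute values and increasing positive coefficients. So they correspond to consecutive convergents of $\beta$ [8, Theorem 172]. After renumbering, $q'_N/q_N\to m_f/m_g$.

For $x\in[0,1)$ put $z_a(x)=\varphi_a(x)-\kappa x\in\mathbb T$. We will show that these functions take only countably many values. Call $x$ *typical* if its orbit visits with the correct frequency all the sets $L_0$ and $L$ given by Lemma 6 for $\varepsilon=\frac12,\frac13,\dots$

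*Step 1: $z$ moves slowly along orbits.* Let $x$ be typical, and write $x_l=x+\gamma_l\in[0,1)$ with $n(\gamma_l)=l$. The point $V_{f^{(l)}(x)}P_a(x)=P_{a_l}(x_l)$ has base $\varphi_a(x)+k_l\beta$ for an integer $k_l$. Hence
$$z_{a_l}(x_l)=z_a(x)+j_l\beta,\qquad j_l=k_l-n(\kappa\gamma_l).$$
We claim that
$$\max_{0\le l<q_{N+1}}|j_l|=o(q_N).\tag{8}$$

By (4) and (F4), $j_{l+l'}-j_l=o(q_N)$ uniformly for $|l'|\le q_N$. The function $E=f_{\xi_N}-g_{\kappa\xi_N}$ of Remark 3 is bounded uniformly in $N$, so $j_{l+q_N}-j_l=O(1)$.

Suppose that $x_l$ and $x_{l+q_N}$ lie in a fixed Lusin set. By Remark 3, $E$ is then $o(1)$ at $((x_l,0),P_{a_l}(x_l))$. Moreover $x_l$ stays away from $0$ and $1$, and $P_{a_l}(x_l)$ stays away from the floor, the roof and the discontinuities. So, for large $N$, we have $\gamma_{l+q_N}-\gamma_l=\xi_N$ and $k_{l+q_N}-k_l=n(\kappa\xi_N)$. That is, $j_{l+q_N}=j_l$.

Thus $j_{l+q_N}\ne j_l$ for only $o(q_{N+1})$ indices $l<q_{N+1}$. Some residue class modulo $q_N$ contains only $o(q_{N+1}/q_N)=o(q_N)$ of them. This proves (8).

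*Step 2: comparison of two orbits.* Let $h=2/q_{N+1}$. Every $x^*\in\mathbb T$ is within $h$ of some $x_l$ with $l<q_{N+1}$. For large $N$ and $x^*$ outside a set of measure $O(\varepsilon)$, we have $x^*\in L_h$ and $x_l\in L$. Lemma 6 then gives
$$\|z_a(x)+j_l\beta-z_{a_l}(x^*)\|\le\varepsilon h.$$
Do the same for a second typical point $x'$ and a label $a'$, and let $\varepsilon\to0$ slowly. For $x^*$ in a set of measure tending to 1, there are $b,b'$ with
$$z_a(x)-z_{a'}(x')=\varphi_b(x^*)-\varphi_{b'}(x^*)+j\beta+o(1/q_{N+1}),\qquad j=o(q_N).$$

Choose $x^*$ also in one fixed set $L_0^*$ of positive measure. Proposition 3, with $K=K_\lambda$ and $c_1=c_0/8$, gives $\varphi_b(x^*)-\varphi_{b'}(x^*)\notin\mathcal N_N(c_0,c_1,c_2)$ for large $N$. Therefore
$$z_a(x)-z_{a'}(x')\notin\mathcal N_N(c_0/2,2c_1,c_2/2)\quad\text{for all large }N.$$
By Lemma 4, the values $z_a(x)$ at typical points lie in finitely many cosets of $\mathbb Z\beta$.

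*Step 3: the cohomological equation.* Some value $z$ is taken on a set of positive measure. For $x\in\mathbb R$ let
$$U(x)=\{u:\ \pi_g(\kappa x+z,u)\in\mathcal Y(x)\}.$$
This set has at most one element, because $F=\{0\}$ for $\rho$. By (1) and the equivariance of $\mathcal Y$,
$$U(x+\gamma)=U(x)+f_\gamma(x)-g_{\kappa\gamma}(\kappa x+z).$$
The set where $U\ne\emptyset$ is thus $\Gamma_\alpha$-invariant and not null, so it is conull. Writing $U(x)=\{u(x)\}$, we obtain (3). The corresponding algebraic joining is bounded by $r\rho$, and it equals $\rho$ by ergodicity. ∎

Together with (5), this gives the following.

**Corollary 9.** *Let $\alpha$ be of type $2$.*

1. *If $T$ and $V$ are not disjoint, then $\omega_f=A\omega_g$ and $S_g=\det A\cdot S_f$ for some $A\in GL_2(\mathbb Q)$.*
2. *$T$ and $V$ are isomorphic if and only if (3) has a solution with $\Gamma=\Gamma_\alpha$ and $\kappa\Gamma_\alpha=\Gamma_\beta$. In that case $A\in GL_2(\mathbb Z)$.*
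3. *$T$ is disjoint from $(T_{ct})_{t\in\mathbb R}$ for every real $c\ne0,1$.*

For the last item, note that $(T_{ct})$ is a von Neumann flow with data $|c|\omega_f$ and $S_f/c$. If it is not disjoint from $T$, then $\det A=1/c$, so $c$ is rational. Then $A$ is the scalar $1/|c|$, and hence $c=1$.

## 6. Failure of rigidity

**Theorem 10.** *Suppose that $\alpha$ is not of type $2$. For every von Neumann flow $(\alpha,f)$ there is a von Neumann flow $(\alpha,g)$ which is isomorphic to it by a non-algebraic isomorphism. Moreover, $g-f$ is of class $C^1$ and is not a measurable coboundary.*

*Proof.* Take $q=q_N$ and $\xi=\xi_N$ along a subsequence with $q^2\xi\to0$. Let $b_1,\dots,b_k$ be the points at which $f$ is not $C^1$. Given $\varepsilon>0$, choose a smooth $\chi:\mathbb T\to[0,1]$, with $C^2$ norm bounded independently of $N$, such that:

- $\chi$ vanishes within $1/(20k)$ of each point $qb_i$;
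- $|\{\chi=0\}|>2/5$, $|\{\chi=1\}|>2/5$ and $|\{0<\chi<1\}|<\varepsilon$.

Put $u(x)=\chi(qx)f^{(q)}(x)$. At every break point $x$ of $f^{(q)}$, the point $qx$ is within $q|\xi|$ of some $qb_i$. So $u\in C^1(\mathbb T)$ and $u'=O(q^2)$. Furthermore,
$$u(x+\alpha)-u(x)=\big(\chi(qx+\xi)-\chi(qx)\big)f^{(q)}(x+\alpha)+\chi(qx)\big(f(x+\xi)-f(x)\big),$$
which has $C^1$ norm $O(q^2|\xi|)+o(1)\to0$.

Let $\tilde f=f+u-u(\cdot+\alpha)$. The formula $\Phi\pi_f(x,s)=\pi_{\tilde f}(x,s+u(x))$ defines an isomorphism. Outside a set of measure $O(\varepsilon)+o(1)$, it fixes $(x,s)$ if $\chi(qx)=0$. If $\chi(qx)=1$, then by (1) it sends $(x,s)$ to
$$(x+\xi,\ s+u(x+\xi)-u(x))=(x+\xi,\ s+o(1)).$$
Thus $\Phi$ is as close to the identity in measure as we wish.

Iterate this step, obtaining roofs $f_j$, maps $\Phi_j$ and indices $N_j$. Choose $\varepsilon_j$, and then $N_j$, so that $f_j-f$ converges in $C^1$ and $g=\lim f_j$ is bounded away from zero. We also require that $\Phi_j\circ\dots\circ\Phi_1$ and their inverses converge in measure. The limit $\Psi$ is an isomorphism from $(\alpha,f)$ to $(\alpha,g)$.

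Let $\psi_j(p)\in\mathbb Z\alpha$ be the displacement of the base at the $j$-th step. By the Borel–Cantelli lemma, almost surely $\psi_j\in\{0,\xi_{N_j}\}$ for large $j$. The function $\chi(qx)$ has period $1/q$. So we may arrange that each of these two values has conditional probability at least $1/3$, given $\psi_1,\dots,\psi_{j-1}$.

If $N_j$ grows fast, the total displacement $\psi=\sum\psi_j$ therefore has a continuous singular law. For an algebraic isomorphism the displacement equals $(\kappa-1)x+z$ modulo $\Gamma_\alpha$, and its law is atomic or absolutely continuous. Hence $\Psi$ is not algebraic.

Suppose that $g-f$ were a coboundary. Composing $\Psi$ with the resulting isomorphism would give an automorphism commuting with $T$, with displacement in $\psi+\mathbb Z\alpha$. Almost surely, for infinitely many $j$, this displacement equals $i\alpha+(1+o(1))\xi_{N_j}$ with $i=o(q_{N_j})$. This contradicts Proposition 3 for the graph joining. ∎

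## 7. Spectral rigidity

In this section each roof has exactly one discontinuity, which we place at $0$. Thus
$$g=m_g+S_g\big(\{y\}-\tfrac12\big)+g_0,$$
where $g_0$ is continuous, piecewise $C^1$ and of zero mean. Fact (F1) applies to $g_0$ with $S=0$ and no jumps. Also $g_0^{(q_N)}\to0$ uniformly, by (F4) and approximation in variation by trigonometric polynomials.

Call a sequence $w_i\in\Gamma_\beta$ *short* if $w_i$ is a sum of a bounded number of terms $\pm\xi_N$, whose indices all tend to infinity with $i$. Suppose that $(w_i)$ is short, that $t_i-m_gn(w_i)$ is bounded, and that $t_i-g_{w_i}$ converges in law to $P$. By (1), (F4) and (F5), the Koopman operators then satisfy
$$V_{t_i}\to\int V_s\,dP(s)\quad\text{weakly}.\tag{9}$$
The next lemma shows that there are no other non-zero weak limits.

**Lemma 11.** *Every sequence $t_i\to\infty$ has a subsequence along which either $V_{t_i}\to0$ weakly on $L^2_0(\nu)$, or $t_i=m_gn(w_i)+O(1)$ for a short sequence $(w_i)$.*

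*Proof.* Here $q_N,\xi_N$ refer to $\beta$, and we omit the index $i$. Let $n=\lfloor t/m_g\rfloor$ and $z=n\beta$. Let $\theta_N\in[-\frac12,\frac12)$ be congruent to $q_Nz$, with $\theta_{-1}=0$, and put $b_N=|\theta_N|q_{N+1}/q_N$. Call $N$ *active* if $b_N\ge1/3$. There are finitely many active indices; let $B$ be the sum of their $b_N$.

The numbers $d_N=\theta_{N+1}-a_{N+1}\theta_N-\theta_{N-1}$ are integers, and $|d_N|\le b_{N-1}+b_N+b_{N+1}$. So $\sum|d_N|\le9B$. The sequence $W_N=q_N\theta_{N-1}-q_{N-1}\theta_N$ starts at $0$, eventually equals $\pm n$, and satisfies $W_{N+1}=-W_N-q_Nd_N$. Hence
$$n=\sum\pm d_Nq_N.$$
If $B$ is bounded along a subsequence, we obtain the second alternative by dropping the terms of bounded index. So assume that $B\to\infty$. By (F4), the base of $V_t(y,s)$ is $y+z+j\beta$ with $j=O(B)$.

*The shift attached to an active index.* For active $N$ put
$$b=\lceil1/(10|\theta_N|)\rceil,\qquad w=b\xi_N,\qquad E_N(y)=g_w(y+z)-g_w(y).$$
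Then $\frac1{10}\le b|\theta_N|\le\frac12$, and consequently
$$|w|\le\frac1{2b_Nq_N},\qquad n(w)\le\frac{q_{N+1}}{2b_N}.\tag{10}$$
For a suitable $0\le l<q_N$ we have $z=\delta+l\beta$ with $\delta=(\theta_N-l\xi_N)/q_N$. Here $n(w)|\delta|\le2$ and $l|w|\le2$. By (2),
$$E_N(y)=[g_w(y+\delta)-g_w(y)]+[g^{(l)}(y+\delta+w)-g^{(l)}(y+\delta)].$$
So $\|E_N\|_1\le4\operatorname{Var}g$, and the contribution of $g_0$ tends to $0$ uniformly as $N\to\infty$. Therefore
$$E_N\in S_g(b\theta_N+\mathbb Z)+o(1),\qquad |E_N|\ge|S_g|/20.\tag{11}$$

Suppose that $N\to\infty$ and $B|w|\to0$. Let $p=(y,s)$ and $V_tp=(y',s')$. By (1) and (2),
$$V_{-t}\pi_g(y'+w,s')=\pi_g\big(y+w,\ s+E_N(y)+g^{(j)}(y+z+w)-g^{(j)}(y+z)\big).$$
The last difference tends to $0$ in measure. Translation of the base by $w$ preserves $\nu$ outside a set of measure $o(1)$. Hence, for continuous $G,H$,
$$\int H(V_tp)\,G(p)\,d\nu=\int H(V_tp)\,G(V_{E_N(y)}p)\,d\nu+o(1).\tag{12}$$

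List the active indices as $N_1>N_2>\cdots$. After a diagonal extraction, one of two cases occurs.

*Case 1: $b_{N_l}\to\infty$ for some $l$.* Take the first such $l$, and let $N=N_l$. Then $N\to\infty$. Since $\sum_{M<N}q_{M+1}/q_M=o(q_N)$, we have $B=b_N+o(q_N)$, and so $B|w|\to0$.

For fixed $r$, the proof of (12) applies to $rw$, with $\sum_{a<r}E_N(y+aw)$ in place of $E_N(y)$. By (10) and (F3), outside a set of measure $o(1)$ there is no crossing in $g_w(\cdot+aw)-g_w$ at $y$ or at $y+z$. There the linear part of $g$ contributes equally to $E_N(y+aw)$ and to $E_N(y)$. So (12) holds with $rE_N$ in place of $E_N$.

We may assume that $b\theta_N$ converges. By (11) and tightness, outside a set of arbitrarily small measure $E_N$ is within $o(1)$ of one of finitely many numbers $e\neq0$. Let $\int G\,d\nu=0$. For each such $e$, the averages $\frac1R\sum_{r<R}G\circ V_{re}$ tend to $0$ in $L^2$. Averaging (12) over $r<R$ shows that $V_t\to0$ weakly on $L^2_0$.

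*Case 2: for each $l$, the index $N_l$ eventually exists and $b_{N_l}$ is bounded.* Then $N_l\to\infty$ and $B=o(q_{N_l})$ for each $l$. Given $R$, we can therefore choose active indices $M_1>\dots>M_R$, depending on $i$, such that $M_R$ and all the gaps tend to infinity and $B=o(q_{M_R})$. We may assume that $E_{M_r}$ converges in law to a measure $Q_r$.

Any two of these functions are asymptotically independent. To see this, let $M>M'$ be two of the indices, and let $M''$ be halfway between them. Let $\psi,\psi'$ be bounded Lipschitz functions. By (2) and (10), translation by $l\beta$ with $l<q_{M''}$ changes $\psi(E_M)$ by $O(q_{M''}/q_M)$ in $L^1$. By (F4), the average of $\psi'(E_{M'})$ over these translations is within $O(q_{M'+1}/q_{M''})$ of its integral. This proves the claim. By (F5), the pair is also asymptotically independent of $p$.

Hence the $R$ functions $G(V_{E_{M_r}(y)}p)-\int G(V_sp)\,dQ_r(s)$ are asymptotically orthogonal. Let $\mathcal J$ be a weak limit of the operators $V_{t_i}$, fixed in advance, and let $\bar Q=\frac1R\sum Q_r$. Averaging (12) gives
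$$\Big\langle\mathcal JH,\ G-\int G\circ V_s\,d\bar Q(s)\Big\rangle=O(R^{-1/2}).$$
The measures $\bar Q$ are tight and supported in $\{|s|\ge|S_g|/20\}$. For a limit $Q$ as $R\to\infty$ we obtain $\mathcal JH=\int(\mathcal JH)\circ V_{-s}\,dQ(s)$. By strict convexity, $\mathcal JH$ is fixed by some $V_s$ with $s\ne0$, so it is constant. Thus $\mathcal J=0$ on $L^2_0$. ∎

For $\gamma\in\Gamma_\alpha$ with $|\gamma|\le\frac12$ and $n=n(\gamma)>0$, let $D_\gamma(x)=\sum_{l<n}(\{x+l\alpha\}-\frac12)$. Write $\operatorname{sinc}\lambda=\sin(\pi\lambda)/(\pi\lambda)$. For $\gamma=\xi_N$, the following lemma is the Fourier form of the trapezoid theorem of [14].

**Lemma 12.** *We have $\int e^{2\pi i\lambda D_\gamma}dx=\operatorname{sinc}(\lambda)\Psi_\gamma(\lambda)$, where $|\Psi'_\gamma|\le2\pi\|D_\gamma\|_\infty$ and $|\Psi_\gamma(1)|\le1/(2n|\gamma|)$. If $q_N|\xi_N|\to\vartheta$ along a subsequence, then $|\Psi_{\xi_N}(\lambda)|\to|\operatorname{sinc}(\vartheta\lambda)|$.*

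*Proof.* The function $D_\gamma$ has slope $n$. At $-l\alpha$, $0\le l<n$, it jumps from some value $e_l+\frac12$ to $e_l-\frac12$. Integrating between the jumps gives the formula, with $\Psi_\gamma(\lambda)=\frac1n\sum_le^{2\pi i\lambda e_l}$. Next,
$$e_{l+1}-e_l=\{-(l+1)\alpha\}-\{\gamma-(l+1)\alpha\}\equiv-\gamma\pmod1.$$
For $\gamma=\xi_N$ this difference equals $-\gamma$, since $\|j\alpha\|>|\xi_N|$ for $0<j<q_N$. Summing geometric progressions gives the remaining claims. ∎

Two flows are *spectrally disjoint* if their maximal spectral types on $L^2_0$ are mutually singular.

**Theorem 13.** *Let $T=(\alpha,f)$ and $V=(\beta,g)$ be von Neumann flows with one discontinuity each, and suppose that they are not spectrally disjoint. Then $|S_f|=|S_g|$. If moreover $\alpha$ is of type $4/3$, then $\omega_f=A\omega_g$ for some $A\in GL_2(\mathbb Z)$.*

*Proof.* Now $q_N,\xi_N$ refer to $\alpha$. Let $\sigma\neq0$ be a measure absolutely continuous with respect to both spectral types. By weak mixing, $\sigma$ has no atoms.

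Put $t_N=m_fq_N$ and take any subsequence. Along a further subsequence, $T_{t_N}\to\int T_s\,dP$ by (9). By Lemma 11, we may also assume that $V_{t_N}$ tends either to $0$ or to some $\int V_s\,dP'$. Here $P,P'$ are compactly supported probability measures, so their Fourier transforms are entire. Both limits describe the weak limit of $e^{2\pi i\lambda t_N}$ in $L^2(\sigma)$. Hence the first possibility is excluded, and $P=P'$. In particular $P'$ has mean zero.

Let $w_N\in\Gamma_\beta\cap[-\frac12,\frac12)$ be such that $n(w_N)$ is the integer nearest to $t_N/m_g$. We have shown that
$$w_N\to0,\qquad m_gn(w_N)-m_fq_N\to0,\qquad \sup_N\|D_{w_N}\|_\infty<\infty,\tag{13}$$
and that $S_fD_{\xi_N}$ and $S_gD_{w_N}$ have the same limit laws. If $q_N|\xi_N|\to\vartheta\in[0,1]$ along a subsequence, Lemma 12 gives
$$|\operatorname{sinc}(S_g\lambda)\,\Psi_{w_N}(S_g\lambda)|\to|\operatorname{sinc}(S_f\lambda)\operatorname{sinc}(\vartheta S_f\lambda)|.$$
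At $\lambda=1/S_g$ the left side vanishes, so $|S_f|\ge|S_g|$. By symmetry, $|S_f|=|S_g|$.

Cancelling the common factor and using equicontinuity, we get $|\Psi_{w_N}(1)|\to\operatorname{sinc}\vartheta$. Call $N$ *good* if $q_N|\xi_N|\le\frac12$. By Lemma 12, $w_N=O(1/q_N)$ for good $N$.

For good $N$, the element $w_N$ is a bounded multiple of a primitive element. Indeed, suppose that $w_N=kv$ with $v\in\Gamma_\beta$ and $k\ge1$. Then $D_{w_N}$ has the $k$ jumps $0,-v,\dots,-(k-1)v$ in an arc of length less than $|w_N|$. Across this arc it decreases by at least $k-O(1)$, so (13) bounds $k$.

If $N$ is not good, then $q_{N+1}<2q_N$, so $a_{N+1}=1$. Also $N\pm1$ are good [8, Theorem 183]. For large $N$, (13) then gives $w_N=w_{N+1}-w_{N-1}=O(1/q_{N-1})$.

Let $\alpha$ be of type $4/3$ and write $q=q_N$. Then $a_{N+1}=O(q^{1/3})$ and $1/q_{N-1}=O(q^{-3/4})$. The preceding bounds and (13) yield
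$$\Delta_N=O(q^{-2/3}),\qquad n(\Delta_N)=o(q^{1/3}).$$
Let $M$ be the first good index with $q_M\ge q^{1/3}$. Then $q_M=O(q^{4/9})$, and so the integer $\Delta_N\wedge w_M$ tends to $0$. Hence, for large $N$, $\Delta_N$ is a multiple of the primitive element dividing $w_M$. That element has coefficient at least $cq^{1/3}$, so $\Delta_N=0$.

By Remark 2, (4) holds with $\Gamma=\Gamma_\alpha$ and some $\kappa$. In particular $\beta$ is of type $4/3$. Exchanging the flows, we obtain (4) in the opposite direction, with some $\kappa'$. The element $(\kappa'\kappa-1)\xi_N$ of $\Gamma_\alpha$ and its coefficient both tend to $0$, so $\kappa'\kappa=1$. Thus $\kappa\Gamma_\alpha=\Gamma_\beta$, and (5) completes the proof. ∎

If $\beta$ is of type $4/3$ and $g$ is piecewise $C^2$, then $\widehat{g_0}(n)/\|n\beta\|=O(|n|^{-2/3})$. So $g_0$ is an $L^2$ coboundary, and $V\cong[\beta,m_g,S_g]$. Theorem 13, Proposition 1 and Corollary 9 now give the classification announced in the Introduction.

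**Corollary 14.** *Let $\alpha$ be of type $4/3$ and let $\beta$ be any irrational. Let $f,g$ be piecewise $C^2$ roofs with one discontinuity each. Then exactly one of the following holds.*

1. *$\omega_f=A\omega_g$ and $S_g=\det A\cdot S_f$ for some $A\in GL_2(\mathbb Z)$. In this case $V$ is isomorphic to $T$.*
2. *$\omega_f=A\omega_g$ and $S_g=-\det A\cdot S_f$ for some $A\in GL_2(\mathbb Z)$. In this case $V$ is isomorphic to the inverse of $T$ and is disjoint from $T$.*
3. *$T$ and $V$ are spectrally disjoint.*

## 8. Logarithmic singularities

Let $g$ be bounded away from zero and of class $C^2$ outside a finite set. Let $d(y)$ be the distance from $y$ to that set. Assume that $g''=O(d^{-2})$, that the limits $A_b^\pm=\lim_{r\to0^+}\mp rg'(b\pm r)$ exist at each singularity $b$, and that
$$C_g=\sum_b(A_b^--A_b^+)\ne0.$$
Then $(\beta,g)$ is called an *Arnold flow*. We have $\int_{d\ge r}g'=(C_g+o(1))\log(1/r)$ as $r\to0$.

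Let $\alpha,\beta$ be of *Roth type*, that is, of type $\tau$ for every $\tau>1$. For every $\varepsilon>0$, Koksma's inequality and the discrepancy estimate in [12] give
$$\Big|\psi^{(n)}-n\int\psi\Big|\le C_\varepsilon n^\varepsilon\operatorname{Var}\psi.\tag{14}$$

Let $\Phi$ be a factor map from an Arnold flow $(\alpha,f)$ onto an Arnold flow $(\beta,g)$, and write $\Phi(x,0)=(\varphi(x),u(x))$. Fix a compact set $L_0\subset(0,1)$ with $|L_0|>0.99$ on which $\varphi,u$ are continuous and $\Phi$ is equivariant. By the Borel–Cantelli lemma we may also require that, for $x\in L_0$ and $l\in\mathbb Z$, the points $x_l=x+l\alpha$ and $\varphi(x)+l\beta$ stay at distance at least $c(1+|l|)^{-2}$ from the singularities.

Apply (14) to truncations of $f$ and $g$. For $x,x_l\in L_0$, $l\geq1$ and every $\varepsilon>0$ we get
$$\varphi(x_l)=\varphi(x)+k_l(x)\beta,\qquad m_gk_l(x)=m_fl+O(l^\varepsilon).\tag{15}$$
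Let $L$ consist of those $x\in L_0$ for which every initial orbit segment has at least $9/10$ of its points in $L_0$. By the maximal ergodic theorem, $|L|\ge0.9$.

**Lemma 15.** *If $x,x'\in L$ and $h=|x-x'|$ is small, then $\|\varphi(x')-\varphi(x)\|\le h^{1/12}$.*

*Proof.* Suppose that this fails along a sequence $h\to0$. Write $y=\varphi(x)$, $y+\delta=\varphi(x')$ and $y_k=y+k\beta$. Then $\delta\to0$ and $|\delta|>h^{1/12}$. Choose $n$ with
$$n|\delta|\log n\to1,\qquad \|n\beta\|\le n^{-1/3};$$
a suitable multiple of a denominator between $n^{0.7}$ and $n^{0.8}$ will do.

For $l\le n^3\le h^{-1/4}$ we have $f^{(l)}(x')-f^{(l)}(x)=O(hl^3)\to0$. For about $4/5$ or more of these $l$, both $x_l$ and $x'_l$ lie in $L_0$. For such $l$, put $k=k_l(x)$ and $j=k_l(x')-k$. By (15) and the continuity of $\varphi,u$ on $L_0$,
$$|j|\le n^{1/100},\qquad\|j\beta\|\to0,\qquad g^{(k+j)}(y+\delta)-g^{(k)}(y)\to0.\tag{16}$$
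Call $k$ *matched* if it arises in this way. Since $u$ is bounded on $L_0$, each $k$ comes from boundedly many $l$. So the matched indices have density at least some fixed $c>0$ in an interval $[0,Cn^3]$.

We claim that, for all but an arbitrarily small fraction of the indices $k\le Cn^3$,
$$\frac12\le\frac{g^{(n)}(y_k+\delta)-g^{(n)}(y_k)}{C_g\operatorname{sgn}\delta}\le2,\qquad d(y_{k+i})\ge n^{-1/10}\ \text{ for }|i|\le n^{1/100}.\tag{17}$$
The second condition follows from (14). For the first, fix a small $\varepsilon$, put $r=n^{\varepsilon-1}$, and split $g(\cdot+\delta)-g$ into three parts.

- The part on $\{d\ge r\}$ has variation $O(|\delta|/r)$. By (14), its Birkhoff sums of length $n$ tend uniformly to $(1-\varepsilon)C_g\operatorname{sgn}\delta$.
- The part on $\{2|\delta|\le d<r\}$ is $O(|\delta|/d)$. By (14), the mean over $k$ of the absolute value of its contribution is $O(\varepsilon)+o(1)$.
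- The set $\{d<2|\delta|\}$ is met only for a fraction $O(n|\delta|)+o(1)=o(1)$ of the indices $k$.

This proves the claim.

Fix $M>4/c$ and cut the interval into progressions of length $M$ and step $n$. Some progression satisfies (17) throughout and contains two matched indices $k$ and $\tilde k=k+bn$. Let $j,\tilde j$ be the corresponding numbers in (16). By (2) and the second part of (17),
$$g^{(bn)}(y_{k+j}+\delta)-g^{(bn)}(y_k+\delta)=O(n^{1/100+1/10-1/3})\to0.$$
Together with (16), this gives
$$g^{(\tilde k+j)}(y+\delta)-g^{(\tilde k+\tilde j)}(y+\delta)=g^{(bn)}(y_k+\delta)-g^{(bn)}(y_k)+o(1).$$
By (17), the right side is bounded and bounded away from $0$. So $j-\tilde j$ is bounded and non-zero. This contradicts $\|(j-\tilde j)\beta\|\to0$. ∎

**Theorem 16.** *Every factor map between Arnold flows $(\alpha,f)$ and $(\beta,g)$ over rotations of Roth type is algebraic. In particular, the flows are isomorphic if and only if (3) has a solution with $\Gamma=\Gamma_\alpha$ and $\kappa\Gamma_\alpha=\Gamma_\beta$, and then $\omega_f\in GL_2(\mathbb Z)\,\omega_g$.*

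*Proof.* Choose $x$ with $x,x+\xi_N\in L$, and let $w_N\in\Gamma_\beta$ be the smallest representative of $\varphi(x+\xi_N)-\varphi(x)$. By Lemma 15 and (15),
$$|w_N|\le q_N^{-1/12},\qquad m_gn(w_N)=m_fq_N+O(q_N^\varepsilon).$$
Hence $\Delta_N=O(q_N^{2\varepsilon-1/12})$ and $n(\Delta_N)=O(q_N^{2\varepsilon})$. Since $\beta$ is of type 2, taking $\varepsilon$ small forces $\Delta_N=0$ for large $N$. By Remark 2, (4) holds on $\Gamma_\alpha$ for some $\kappa$.

Put $z(x)=\varphi(x)-\kappa x$ for $x\in[0,1)$. Let $x,x'\in L_0$ be points whose orbits visit $L$ with frequency $|L|$. Their orbit segments of length $q_N$ can be paired bijectively, with paired points at most $3/q_N$ apart. For large $N$, some pair has both points in $L$. Then Lemma 15, (15) and (4) give
$$z(x)-z(x')=j_N\beta+O(q_N^{-1/12}),\qquad j_N=O(q_N^\varepsilon).$$
The Diophantine condition on $\beta$ forces $j_{N+1}=j_N$ for large $N$. So $z(x)-z(x')\in\mathbb Z\beta$.

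Thus $z$ is constant on a set of positive measure. Step 3 of the proof of Theorem 8 now applies with $\mathcal Y(x)=\{\Phi(x,0)\}$; here $U(x)$ has at most one element because $V$ is aperiodic. The last assertion follows from (5). ∎

**Problem.** Our spectral argument uses the explicit law of $D_\gamma$ and is limited to one jump. Is the rational span of the coordinates of $\omega_f$ a spectral invariant for roofs with several jumps, for almost every $\alpha$?

## References

[1] D. V. Anosov, A. B. Katok, *New examples in smooth ergodic theory. Ergodic diffeomorphisms*, Trans. Moscow Math. Soc. 23 (1970).

[2] P. Berk, A. Kanigowski, *Spectral disjointness of rescalings of some surface flows*, J. London Math. Soc. 103 (2021).

[3] C. Dong, A. Kanigowski, *Rigidity of a class of smooth singular flows on $\mathbb T^2$*, arXiv:1811.00184.

[4] K. Frączek, J. Kułaga-Przymus, M. Lemańczyk, *Non-reversibility and self-joinings of higher orders for ergodic flows*, J. Anal. Math. 122 (2014).

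[5] K. Frączek, M. Lemańczyk, *A class of special flows over irrational rotations which is disjoint from mixing flows*, Ergodic Theory Dynam. Systems 24 (2004).

[6] K. Frączek, M. Lemańczyk, *On mild mixing of special flows over irrational rotations under piecewise smooth functions*, Ergodic Theory Dynam. Systems 26 (2006).

[7] K. Frączek, M. Lemańczyk, *Smooth singular flows in dimension 2 with the minimal self-joining property*, Monatsh. Math. 156 (2009).

[8] G. H. Hardy, E. M. Wright, *An Introduction to the Theory of Numbers*, Oxford University Press.

[9] A. Iwanik, M. Lemańczyk, C. Mauduit, *Piecewise absolutely continuous cocycles over irrational rotations*, J. London Math. Soc. 59 (1999).

[10] A. Kanigowski, M. Lemańczyk, C. Ulcigrai, *On disjointness properties of some parabolic flows*, Invent. Math. 221 (2020).

[11] A. Kanigowski, A. V. Solomko, *On isomorphism problem for von Neumann flows with one discontinuity*, arXiv:1610.02712.

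[12] L. Kuipers, H. Niederreiter, *Uniform Distribution of Sequences*, Wiley, 1974.

[13] J. von Neumann, *Zur Operatorenmethode in der klassischen Mechanik*, Ann. of Math. 33 (1932).

[14] D. Ralston, F. M. Tangerman, J. J. P. Veerman, H. Wu, *Birkhoff measures, Birkhoff sums, and discrepancies*, arXiv:2511.22802.

[15] M. Ratner, *Rigidity of horocycle flows*, Ann. of Math. 115 (1982).

[16] M. Ratner, *Horocycle flows, joinings and rigidity of products*, Ann. of Math. 118 (1983).

[17] M. Sheng, *Spectral orthogonality of special flows*, arXiv:2511.20825.

[18] W. A. Veech, *Strict ergodicity in zero dimensional dynamical systems and the Kronecker–Weyl theorem mod 2*, Trans. Amer. Math. Soc. 140 (1969).

[19] Y. Zhai, *Special flow systems with the minimal self-joining property*, arXiv:2507.10962.
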